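\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ceil}[1]{\left\lceil #1\right\rceil}

\begin{document}
\title{The generalized Tuza conjecture holds asymptotically}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given an $r$-uniform hypergraph $G$, write $\tau(G)$ for the least number of $(r-1)$-sets such that every edge contains one of them, and $\nu(G)$ for the largest number of edges no two of which share $r-1$ vertices. Extending a conjecture of Tuza on triangles, Aharoni and Zerbib conjectured that $\tau(G)\le\ceil{(r+1)/2}\nu(G)$. We prove this asymptotically: as $r\to\infty$,
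\[ \tau(G)\le\left(\tfrac12+o(1)\right)r\,\nu(G)\quad\text{for every $r$-uniform hypergraph $G$.} \]
The constant $1/2$ is best possible. Basit and Galvin had obtained this bound for the random hypergraph $H_r(n,p)$, and the exact conjecture for $H_r(n,p)$ when $r\le5$. We also show that $H_r(n,p)$ satisfies the exact conjecture with high probability for every $r$ and every $p=p(n)$, and that for the worst $p$ its ratio $\tau/\nu$ has order $r/\ln r$.
\end{abstract}

\section{Introduction}

Let $G$ be a finite graph. Write $\nu_t(G)$ for the largest number of pairwise edge-disjoint triangles in $G$, and $\tau_t(G)$ for the least number of edges whose removal leaves no triangle. Removing the edges of a largest packing shows that $\tau_t(G)\le3\nu_t(G)$, and Tuza proposed that the factor $3$ can be lowered.

\begin{conj}[Tuza~\cite{tuza}]\label{conj:tuza}
Every graph $G$ satisfies $\tau_t(G)\le2\nu_t(G)$.
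\end{conj}

Haxell~\cite{haxell} obtained the factor $66/23$, which has recently been improved~\cite{wang-tuza,third}. For random graphs the conjecture was proved by Kahn and Park~\cite{kp} and by Bennett, Cushman and Dudek~\cite{bcd}.

This paper concerns the extension of Conjecture~\ref{conj:tuza} to $r$-uniform hypergraphs due to Aharoni and Zerbib. We prove it for all hypergraphs up to a factor that tends to $1$ as $r\to\infty$, and we prove it exactly for random hypergraphs.

\subsection{Notation and definitions}

An \emph{$r$-graph} $G$ is a family of $r$-subsets (\emph{edges}) of a finite vertex set. We call an $(r-1)$-set of vertices a \emph{face}, and write $\partial e$ for the set of the $r$ faces contained in an $r$-set $e$. The \emph{co-degree} $d_G(\sigma)$ of a face $\sigma$ is the number of edges containing it. Two distinct $r$-sets are \emph{adjacent} if they share a face.

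Throughout, a \emph{matching} is a set of pairwise non-adjacent edges, and a \emph{cover} is a set of faces meeting $\partial e$ for every edge $e$. We write $\nu(G)$ for the largest size of a matching and $\tau(G)$ for the least size of a cover. (These are $\nu^{(r-1)}$ and $\tau^{(r-1)}$ in \cite{az,bg}.) The faces of a maximum matching form a cover, so $\tau(G)\le r\nu(G)$.

\begin{conj}[Aharoni--Zerbib~\cite{az}]\label{conj:az}
Every $r$-graph $G$ satisfies $\tau(G)\le\ceil{\frac{r+1}{2}}\nu(G)$.
\end{conj}

Equality holds for the complete $r$-graph on $r+1$ vertices. Progress for general $r$ has been of two kinds. The first concerns the fractional cover number $\tau^*$, which lies between $\nu$ and $\tau$. Guruswami and Sandeep~\cite{gs} proved $\tau\le(r/2+O(\sqrt{r\ln r}))\tau^*$, and Wang~\cite{wang}, improving on \cite{bmssz}, proved $\tau^*\le\frac{r+1}{2}\nu$. Each of these inequalities uses up the whole conjectured factor, so together they do not improve on $\tau\le r\nu$.

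The second concerns the random $r$-graph $H_r(n,p)$, in which the $r$-subsets of an $n$-set are edges independently with probability $p$. Basit and Galvin~\cite{bg} showed that, for any $p=p(n)$, it satisfies Conjecture~\ref{conj:az} w.h.p.\footnote{That is, with probability tending to $1$ as $n\to\infty$, with $r$ fixed.} when $r\in\{3,4,5\}$. They also showed that w.h.p.\ $\tau\le0.938\,r\nu$ for $r\ge6$, and that $0.938$ can be replaced by any constant above $1/2$ when $r$ is large.

\subsection{Results and organization}

Our main theorem removes the randomness from the last statement.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that, for every $r\ge3$ and every $r$-graph $G$,
\[ \tau(G)\le\left(\frac12+\frac{C}{(\ln r)^{1/10}}\right)r\,\nu(G). \]
\end{thm}

Thus the supremum of $\tau/\nu$ over all $r$-graphs is $(1/2+o(1))r$. To our knowledge, no bound $\tau\le cr\nu$ with a constant $c<1$ was previously known for arbitrary $r$-graphs and large $r$. For random hypergraphs we settle the remaining cases of the exact conjecture.

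\begin{thm}\label{thm:random}
For every $r\ge6$ and every $p=p(n)$, w.h.p.
\[ \tau(H_r(n,p))\le\ceil{\frac{r+1}{2}}\nu(H_r(n,p)). \]
\end{thm}

When $r$ is large, random hypergraphs are in fact far from extremal.

\begin{thm}\label{thm:order}
Let $r\ge3$ and $H=H_r(n,p)$. For every $p=p(n)$, w.h.p.\ $\tau(H)\le\left(\frac{4r}{\ln r}+4\right)\nu(H)$. For $p=r/n$, w.h.p.\ $\tau(H)\ge\frac{r}{33\ln r}\,\nu(H)$.
\end{thm}

\begin{remark}
The upper bound in Theorem~\ref{thm:order} follows quickly from \cite{bg} and the recent bounds on Tur\'an systems in \cite{pikhurko,gkpw}; the lower bound shows that its order is correct. We do not prove the exact form of Conjecture~\ref{conj:az} for arbitrary $r$-graphs, and Theorem~\ref{thm:main} gives nothing new for small $r$.
\end{remark}

Theorem~\ref{thm:main} is deduced from two rounding results, one for covers and one for matchings. Set
\[ \eps=(\ln r)^{-1/10},\qquad R=\frac{r+1}{2}+\eps r, \]
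and write $x_+=\max\{x,0\}$. For an edge $e$, let $\mathcal A_e$ be the set of vectors $(a_\sigma)_{\sigma\in\partial e}$ whose entries are at least $\eps$ and sum to $R$. Given non-negative weights $q=(q_\sigma)$ and $z=(z_\sigma)$ on the faces, define
\[ \Pi_e(q)=\max_{a\in\mathcal A_e}\prod_{\sigma\in\partial e}\left(1-\frac{q_\sigma}{a_\sigma}\right)_+,\qquad
U_e(q,z)=\min\{1,r^{1/8}\Pi_e(q)\}\exp\Big(-\sum_{\sigma\in\partial e}z_\sigma\Big). \]

\begin{thm}\label{thm:cover}
Let $r$ be sufficiently large. For every $r$-graph $G$ and all non-negative $q$ and $z$,
\[ \tau(G)\le(1+5\eps)\sum_\sigma q_\sigma+\sum_\sigma z_\sigma+\frac12\sum_{e\in G}U_e(q,z)+\frac32\nu(G). \]
\end{thm}

\begin{thm}\label{thm:matching}
Let $r$ be sufficiently large. Let $G=G_0\sqcup G_1$ be an $r$-graph with a linear order $\prec$ on its edges in which $G_0$ precedes $G_1$, and with edge weights $x_e\in(0,1/r]$. For $e\in G$ and $\sigma\in\partial e$, put
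\[ s_{e\sigma}=\sum\{x_f: f\in G_1,\ f\prec e,\ f\supset\sigma\}. \]
Suppose that $G_0$ has all co-degrees at most $4\eps^{-6}$, that all $s_{e\sigma}$ are less than $1$, and that every $e\in G_1$ satisfies $x_e\le\eps^3/r$ and
\begin{equation}\label{eq:room}
x_e\le r^{-3/4}\prod_{\sigma\in\partial e}(1-s_{e\sigma}).
\end{equation}
Then $\nu(G)\ge(1-2\eps)\sum_{e\in G}x_e$.
\end{thm}

The two results are linked by a fixed point argument. Roughly, each edge receives a weight proportional to its chance $U_e$ of being left uncovered, and it distributes $R\approx r/2$ times that weight among its faces to form $q$. At a fixed point, Jensen's inequality produces an order satisfying \eqref{eq:room}. Edges with large $U_e$ form $G_0$ and are covered two at a time; this is what happens in the complete $r$-graph on $r+1$ vertices. The weights $z$ serve only to keep the co-degrees of $G_0$ small.

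For Theorem~\ref{thm:random} we use the matchings of \cite{bg}, together with Tur\'an systems and the following cover.

\begin{thm}\label{thm:greedy}
Let $r\ge3$ and suppose that $np\to d\in(0,\infty)$. Define $g(d)\in(0,1)$ by
\[ \int_0^{1-g(d)}\exp(d\,v^{r-1})\,\mathrm dv=1. \]
Then w.h.p.\ $\tau(H_r(n,p))\le(g(d)+o(1))\binom{n}{r-1}$.
\end{thm}

\paragraph{Conventions}
In Lemma~\ref{lem:mart} and Sections~\ref{sec:cover}--\ref{sec:main}, $r$ is sufficiently large, and asymptotic notation refers to $r\to\infty$, uniformly in $G$. In Sections~\ref{sec:greedy} and~\ref{sec:random}, $r$ is fixed and $n\to\infty$. There and in the appendix we write $H=H_r(n,p)$, $k=r-1$ and $N=\binom nk$.

\paragraph{Outline}
Section~\ref{sec:tools} contains the probabilistic tools. Theorems~\ref{thm:cover} and~\ref{thm:matching} are proved in Sections~\ref{sec:cover} and~\ref{sec:matching}, and Theorem~\ref{thm:main} is deduced in Section~\ref{sec:main}. Sections~\ref{sec:greedy} and~\ref{sec:random} treat random hypergraphs and can be read independently. One numerical inequality is deferred to Appendix~\ref{app}.

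\section{Probabilistic tools}\label{sec:tools}

We use Chernoff's bound in the form $\Pr(X\le\mu-t)\le\exp(-t^2/(2\mu))$, for binomial $X$ with mean $\mu$ and $t\ge0$. Also, adding an edge changes $\tau$ by at most $1$, so McDiarmid's inequality~\cite{mcd} shows that for fixed $r\ge3$,
\begin{equation}\label{eq:conc}
\tau(H_r(n,p))=\E\,\tau(H_r(n,p))+o(n^{r-1})\quad\text{w.h.p.}
\end{equation}

The next lemma is a Bernstein-type inequality adapted to Section~\ref{sec:matching}.

\begin{lemma}\label{lem:mart}
Let $(V_f)_{f\in\Gamma}$ be finitely many martingales with respect to one finite filtration, taking values in $[0,2r^{-1/2}]$, with deterministic initial values $y_f$ and with final values $X_f$. Suppose that at each step at most four of them change. Put $\gamma=r^{-1/8}$. Then for any constants $c_f\in[0,1]$,
\[ \Pr\Big(\sum_f c_fX_f>(1+\gamma)\sum_f c_fy_f+\gamma\Big)\le\exp(-r^{1/8}/2). \]
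\end{lemma}

\begin{proof}
Replacing $V_f$ by $c_fV_f$, we may assume that every $c_f$ is $1$. Let $\beta=r^{1/4}$ and $\phi(v)=\beta v-4\beta^2v^2$. On $[0,2r^{-1/2}]$ we have $0\le\phi'\le\beta$ and $\beta v/(1+\gamma)\le\phi(v)\le\beta v$.

Consider one step, conditioned on the past. Let $\Delta_f$ be the increment of $V_f$, and $D$ the increment of $\sum_f\phi(V_f)$. Then $\E D=-4\beta^2\sum_f\E\Delta_f^2$. Since at most four $\Delta_f$ are non-zero, $D^2\le4\beta^2\sum_f\Delta_f^2$ and $|D|\le8r^{-1/4}\le1$. Hence $\E\,\ee^D\le1+\E D+\E D^2\le1$. It follows that
\[ \E\exp\Big(\frac{\beta}{1+\gamma}\sum_fX_f\Big)\le\exp\Big(\beta\sum_fy_f\Big), \]
and Markov's inequality completes the proof.
\end{proof}

For Theorem~\ref{thm:order} we need the Kleitman--Winston bound; see \cite[Lemma~1]{samotij}.

\begin{lemma}\label{lem:kw}
Let $j$ be a positive integer, $\beta\in[0,1]$ and $M'\ge\ee^{-\beta j}M$. Suppose that, in a graph on $M$ vertices, every set $W$ of at least $M'$ vertices spans at least $\beta\binom{|W|}{2}$ edges. Then the graph has at most $\binom Mj\binom{M'}{j}$ independent sets of size $2j$.
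\end{lemma}

\section{Proof of Theorem~\ref{thm:cover}}\label{sec:cover}

We give each face $\sigma$ a random threshold $t(\sigma)$ and, up to a rescaling, put $\sigma$ in the cover when $t(\sigma)<q_\sigma$. The thresholds of the $r$ faces of an edge will be almost evenly spread over $[0,1]$. This allows a rounding similar to that in Lov\'asz's theorem on $r$-partite hypergraphs~\cite{lovasz}.

The construction borrows three ideas. Thresholds are sums of vertex labels, as in Frankl and R\"odl~\cite{fr}. Local failures are repaired using a small reserve of vertices, as in Pikhurko~\cite{pikhurko}. Edges with very atypical labels are recognized by all their faces, as in Guruswami and Sandeep~\cite{gs}.

\subsection{The thresholds}

Identify $\mathbb R/\mathbb Z$ with $[0,1)$. Independently, give each vertex $v$ a uniform label $\ell_v\in\mathbb R/\mathbb Z$, and a class, which is $1$ with probability $\eps$ and $0$ otherwise. Let $\zeta_0,\zeta_1$ be two further independent uniform elements of $\mathbb R/\mathbb Z$. For a vertex set $A$ and $i\in\{0,1\}$, let $A^i$ be the set of its vertices of class $i$, and put
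\[ w_i(A)=\zeta_i+\sum_{v\in A^i}\ell_v\in[0,1). \]
Set $L=(\ln r)^2$ and $K=\eps^{-5}$. Call $A$ \emph{patchy} if there is an arc $I$ of $\mathbb R/\mathbb Z$ such that
\[ |\{v\in A^0:\ell_v\in I\}|<(1-2\eps)r|I|-L\quad\text{or}\quad|\{v\in A^1:\ell_v\in I\}|<\tfrac12\eps r|I|-L. \]
Every subset of a patchy set is patchy. Call $A$ \emph{deficient} if there is $s\in[0,1]$ such that
\[ |\{v\in A^0:w_0(A-v)<s\}|<(1-3\eps)rs-K. \]
This property depends on $A$ only through $A^0$. The threshold of a face is
\[ t(\sigma)=\begin{cases}\min\{w_0(\sigma),\,w_1(\sigma)/(\ln r)^3\}&\text{if $\sigma$ is deficient,}\\ w_0(\sigma)&\text{otherwise.}\end{cases} \]

\begin{lemma}\label{lem:face}
A given face $\sigma$ is patchy with probability at most $1/r$, and $\Pr(t(\sigma)<s)\le(1+\eps)s$ for all $s\ge0$.
\end{lemma}

\begin{proof}
If $\sigma$ is patchy, shrink the arc $I$ until its endpoints are multiples of $1/r$, losing length at most $2/r$. For the new arc, one of the two counts is less than $(1-\eps/2)\mu-L/2$, where $\mu$ is its mean. For a fixed arc and class, Chernoff's bound shows that this has probability at most $\exp(-\eps L/2)$. The first assertion follows by a union bound over $O(r^2)$ choices.

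If $\sigma$ is deficient, then $j=\lfloor rs\rfloor$ is at least $K-1$, and fewer than $(1-3\eps)j$ vertices $v\in\sigma^0$ have $w_0(\sigma)-\ell_v\in[0,j/r)$. Because of the shift $\zeta_0$, the value $w_0(\sigma)$ is independent of all labels and classes. So for fixed $j$ this count is binomial, with mean between $(1-2\eps)j$ and $j$. Hence
\[ \Pr(\sigma\text{ is deficient})\le\sum_{j\ge K-1}\exp(-\eps^2j/2)=O(\eps^{-2})\exp(-\eps^{-3}/2)\le(\ln r)^{-4}. \]
Finally, $w_1(\sigma)$ is uniform and independent of deficiency. So $\Pr(t(\sigma)<s)\le s+s/\ln r\le(1+\eps)s$.
\end{proof}

\begin{lemma}\label{lem:spread}
If an $r$-set $e$ is not patchy, then for every $s\in[0,1]$ at least $(1-3\eps)rs-K$ of its faces have threshold less than $s$.
\end{lemma}

\begin{proof}
This is immediate if $e$ is not deficient or if $rs\le1$. For $v\in e^0$, the condition $w_0(e-v)<s$ says that $\ell_v$ lies in a certain arc of length $s$. At least $(1-2\eps)rs-L$ vertices do so, which is enough if $\eps rs\ge L$.

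In the remaining case $e$ is deficient and $1<rs<L/\eps$. For $v\in e^1$ the face $e-v$ is also deficient, so $t(e-v)<s$ whenever $\ell_v$ lies in a certain arc of length $s(\ln r)^3<1$. The number of such $v$ is at least $\frac12\eps rs(\ln r)^3-L\ge rs$.
\end{proof}

\subsection{The cover}

Let $C_1$ be the set of faces $\sigma$ with $(1-3\eps)t(\sigma)<q_\sigma$.

\begin{lemma}\label{lem:miss}
The probability that an edge $e$ is not patchy and has no face in $C_1$ is at most $r^{1/8}\Pi_e(q)$.
\end{lemma}

\begin{proof}
List the faces of $e$ as $\sigma_1,\dots,\sigma_r$ so that their weights satisfy $q_1\le\dots\le q_r$, and put $a_i=i/r+\eps$. This is a vector in $\mathcal A_e$.

Condition on $e$ not being patchy and on the multiset of its $r$ thresholds. Permuting the labels and classes among the vertices of $e$ preserves the conditioning and permutes the thresholds. So the thresholds are assigned to the faces in uniformly random order. Let $n_i$ be the number of them that are less than $q_i/(1-3\eps)$. If we assign thresholds to $\sigma_r,\sigma_{r-1},\dots$ in turn, keeping each face out of $C_1$, then $(i-n_i)_+$ of the $i$ remaining choices are allowed for $\sigma_i$. The conditional probability that $e$ has no face in $C_1$ is therefore $\prod_i(1-n_i/i)_+$.

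Suppose this product is non-zero, so that $n_i<i$ for all $i$. Then $q_i/(1-3\eps)<1$, and Lemma~\ref{lem:spread} gives $n_i\ge rq_i-K$. In particular $a_i-q_i\ge\eps-K/r\ge\eps/2$, and
\[ 1-\frac{n_i}{i}\le1-\frac{n_i}{ra_i}\le\frac{a_i-q_i+K/r}{a_i}\le\left(1-\frac{q_i}{a_i}\right)\left(1+\frac{2K}{\eps r}\right). \]
So the product is at most $\exp(2\eps^{-6})\Pi_e(q)\le r^{1/8}\Pi_e(q)$.
\end{proof}

Fix a maximum matching of $G$, and let $C_2$ consist of the patchy sets among its $r\nu(G)$ faces. Every edge contains one of these $r\nu(G)$ faces, so $C_2$ covers all patchy edges. Let $C_3$ contain each face $\sigma$ independently with probability $1-\exp(-z_\sigma)$. By Lemma~\ref{lem:face},
\[ \E|C_1\cup C_2\cup C_3|\le(1+5\eps)\sum_\sigma q_\sigma+\nu(G)+\sum_\sigma z_\sigma. \]
By Lemma~\ref{lem:miss}, the set $G'$ of edges left uncovered satisfies $\E|G'|\le\sum_eU_e(q,z)$.

Take a maximal family of disjoint pairs of adjacent edges in $G'$, and cover each pair by its common face. The unpaired edges form a matching, and we cover them with one face each. This uses at most $(|G'|+\nu(G))/2$ further faces. Taking expectations proves Theorem~\ref{thm:cover}.\qed

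\section{Proof of Theorem~\ref{thm:matching}}\label{sec:matching}

We construct a random matching that contains each edge $e$ with probability at least $(1-2\eps)x_e$. The selection rule is essentially the one used by Blikstad, Svensson, Vintan and Wajc~\cite{bsvw} for online matchings in graphs; a related reweighting appears in Martinsson and Steiner~\cite{ms}. The work here is to control the $r$ faces of an edge simultaneously.

\subsection{The process}

Put $y_e=(1-\eps)x_e$, $\lambda=r^{-1/2}$ and $\gamma=r^{-1/8}$. Let $\Gamma(e)$ be the set of edges adjacent to $e$ that precede it. We go through the edges in order, writing $\xi_e$ for the indicator that $e$ is selected. On reaching $e$, set
\[ W_e=y_e\prod_{f\in\Gamma(e)}\frac{1-\xi_f}{1-P_f},\qquad P_e=\begin{cases}W_e&\text{if }W_e\le\lambda,\\0&\text{otherwise,}\end{cases} \]
and select $e$ with conditional probability $P_e$. If an edge of $\Gamma(e)$ has been selected then $P_e=0$, so the selected edges form a matching.

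Fix $e$, and write $\Gamma=\Gamma(e)$ and $s_\sigma=s_{e\sigma}$. Note that \eqref{eq:room} also holds if $e\in G_0$, since then every $s_\sigma$ is $0$. Let $\Pr^*$ be the law of the process on the edges before $e$, modified by forcing $\xi_f=0$ for $f\in\Gamma$; all $W_f$ and $P_f$ are still computed by the formulas above. Comparing the probabilities of a given history shows that $W_e/y_e$ is the density of $\Pr^*$ with respect to $\Pr$. Hence
\begin{equation}\label{eq:tilt}
\Pr(\xi_e=1)=\E\big[W_e\mathbf 1_{\{W_e\le\lambda\}}\big]=y_e\,{\Pr}^*(W_e\le\lambda).
\end{equation}
It suffices to show that $\Pr^*(W_e\le\lambda)\ge1-\eps$, and from now on we work under $\Pr^*$. For $S\subseteq\Gamma$ write $\pi(S)=\prod_{f\in S}(1-P_f)$. Then $W_e=y_e/\pi(\Gamma)$, and
\begin{equation}\label{eq:tele}
1-\pi(S)=\sum_{f\in S}P_f\,\pi(\{f'\in S:f'\prec f\}).
\end{equation}

\subsection{Rows and columns}

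Every $f\in\Gamma$ has the form $e-v+w$. Group these edges into \emph{rows} according to $v$, and into \emph{columns} according to $w$. We write $\Gamma_\sigma$ for the row of edges containing $\sigma\in\partial e$. A row and a column share at most one edge, so each column has at most $r$ members. Two members of $\Gamma$ are adjacent exactly when they lie in the same row or the same column. An edge $f'\prec e$ outside $\Gamma$ is adjacent to at most four members of $\Gamma$, since adjacency to $e-v+w$ requires $|e\setminus f'|=2$, $v\in e\setminus f'$ and $w\in f'\setminus e$.

For $f\in\Gamma$, let $\rho_f$ be the value of $\pi$ on the earlier members of its row, and $\kappa_f$ the value on the earlier members of its column. Define a martingale $V_f$ as follows. It starts at $y_f$, it is multiplied by $(1-\xi_{f'})/(1-P_{f'})$ whenever an edge $f'\in\Gamma(f)\setminus\Gamma$ is processed, and it is stopped if it exceeds $\lambda$. Let $X_f$ be its final value. If $V_f$ is never stopped then $X_f=W_f\rho_f\kappa_f$, and otherwise $X_f>\lambda\ge P_f$. In both cases
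\begin{equation}\label{eq:PX}
P_f\rho_f\kappa_f\le X_f.
\end{equation}
The $V_f$ take values in $[0,2\lambda]$ and at most four change at each step, so Lemma~\ref{lem:mart} applies to them.

Write $y(S)$ and $X(S)$ for sums over $S$. By hypothesis,
\begin{equation}\label{eq:rowmass}
y(\Gamma_\sigma)\le(1-\eps)s_\sigma+4\eps^{-6}/r.
\end{equation}
Call a column \emph{heavy} if it has more than $\eps^3r$ members in $G_0$, and \emph{light} otherwise. Since $|\Gamma\cap G_0|\le4\eps^{-6}r$, there are at most $4\eps^{-9}$ heavy columns. Thus in any row, the edges that lie in $G_0$ or in a heavy column satisfy
\begin{equation}\label{eq:few}
\sum P_f\le(4\eps^{-6}+4\eps^{-9})\lambda\le\gamma.
\end{equation}
Let $h(v)=-\ln(1-v)/v=\sum_{j\ge0}v^j/(j+1)$. On $[0,1-\eps/3]$ we have $1\le h\le3/\eps$ and $0\le h'\le3/\eps$. Put $h_\sigma=h((1-\eps/2)s_\sigma)$.

\begin{claim}\label{claim:good}
With probability at least $1-\eps$, all of the following hold.
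\begin{enumerate}
\item[(a)] $X(\Gamma_\sigma)\le(1+\gamma)y(\Gamma_\sigma)+\gamma$ for every $\sigma\in\partial e$.
\item[(b)] $\sum_\sigma h_\sigma X(\Gamma_\sigma)\le(1+\gamma)\sum_\sigma h_\sigma y(\Gamma_\sigma)+1$.
\item[(c)] $X(Q\cap G_0)\le1-3\eps/4$ for every heavy column $Q$.
\item[(d)] $X(Q)\le5\eps^3$ for every light column $Q$, and $X(Q\cap G_1)\le5\eps^3$ for every heavy column $Q$.
\end{enumerate}
\end{claim}

\begin{proof}
Each part comes from Lemma~\ref{lem:mart}. Part (a) is direct. For (b), take $c_f=\eps h_\sigma/3$ on $\Gamma_\sigma$. For (c), use $y(Q\cap G_0)\le1-\eps$. The sets in (d) are disjoint, each has $y$-weight at most $2\eps^3$, and their total $y$-weight is at most $2r$ by \eqref{eq:rowmass}. We can therefore merge them into at most $r\eps^{-3}+1$ groups of $y$-weight at most $4\eps^3$, and apply the lemma to each group. In all, the lemma is used at most $r^2$ times, and $r^2\exp(-r^{1/8}/2)\le\eps$.
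\end{proof}

\subsection{Bounding \texorpdfstring{$W_e$}{the weight}}

Assume (a)--(d); we show that $W_e\le\lambda$. First,
\begin{equation}\label{eq:induct}
\rho_f\ge\eps/2\ \text{ for all }f\in\Gamma,\qquad\kappa_f\ge1-10\eps^2\ \text{ for all $f$ in light columns.}
\end{equation}
Indeed, suppose this holds for all edges before $f\in\Gamma_\sigma$. If the column $Q$ of $f$ is light, then \eqref{eq:tele}, \eqref{eq:PX} and (d) give $1-\kappa_f\le(2/\eps)X(Q)\le10\eps^2$. In the row of $f$, use \eqref{eq:few} for the edges in heavy columns and \eqref{eq:PX} for the others. With (a) and \eqref{eq:rowmass}, this gives
\[ 1-\rho_f\le\gamma+\frac{X(\Gamma_\sigma)}{1-10\eps^2}\le1-\frac\eps2. \]
So \eqref{eq:induct} follows by induction.

Next let $Q$ be a heavy column. An edge $f\in G_0$ is preceded only by edges of $G_0$, so $\rho_f\ge1-\gamma$ by \eqref{eq:few}. Using (c) and (d),
\[ 1-\pi(Q)\le\sum_{f\in Q}\frac{X_f}{\rho_f}\le\frac{1-3\eps/4}{1-\gamma}+10\eps^2\le1-\frac\eps2. \]
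The heavy columns therefore contribute at most $4\eps^{-9}\ln(2/\eps)=o(\ln r)$ to $-\ln\pi(\Gamma)$.

Finally, let $S_\sigma$ be the part of $\Gamma_\sigma$ in light columns. For $f\in S_\sigma$, \eqref{eq:few} gives $\pi(\{f'\in S_\sigma:f'\prec f\})\le\rho_f/(1-\gamma)$. So by \eqref{eq:tele}, \eqref{eq:PX} and \eqref{eq:induct}, followed by (a) and \eqref{eq:rowmass},
\[ 1-\pi(S_\sigma)\le(1+11\eps^2)X(\Gamma_\sigma)\le(1-\eps/2)s_\sigma+2\gamma. \]
The second bound gives $h(1-\pi(S_\sigma))\le(1+6\gamma/\eps)h_\sigma$, and then the first gives $-\ln\pi(S_\sigma)\le(1+12\eps^2)h_\sigma X(\Gamma_\sigma)$. Summing, and using (b), \eqref{eq:rowmass} and $h_\sigma\le h(s_\sigma)$, we obtain
\[ -\sum_\sigma\ln\pi(S_\sigma)\le\sum_\sigma s_\sigma h(s_\sigma)+O(\eps^{-7})=-\sum_\sigma\ln(1-s_\sigma)+o(\ln r). \]
Hence, by \eqref{eq:room},
\[ W_e=\frac{y_e}{\pi(\Gamma)}\le\frac{r^{o(1)}x_e}{\prod_\sigma(1-s_\sigma)}\le r^{-3/4+o(1)}\le\lambda. \]
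Now \eqref{eq:tilt} and Claim~\ref{claim:good} give $\Pr(\xi_e=1)\ge(1-\eps)^2x_e$. Summing over $e$ proves Theorem~\ref{thm:matching}.\qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Since $\tau\le r\nu$, we may assume that $r$ is large, by increasing $C$. We look for weights to which Theorems~\ref{thm:cover} and~\ref{thm:matching} can both be applied.

\subsection{A fixed point}

Given $u\in[0,1]^G$ and a vector $a_e=(a_{e\sigma})\in\mathcal A_e$ for each edge $e$, define
\begin{equation}\label{eq:defs}
\begin{aligned}
m_e&=\frac{\min\{u_e,\eps^4\}}{\eps r},&\qquad q_\sigma&=\sum_{e\supset\sigma}m_ea_{e\sigma},\\
b_e&=(u_e-\eps^4/2)_+,& z_\sigma&=\Big(\sum_{e\supset\sigma}b_e-\eps^{-2}\Big)_+.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:fixed}
We can choose $u$ and $(a_e)$ so that, for every edge $e$, we have $u_e=U_e(q,z)$ and $a_e$ attains the maximum in the definition of $\Pi_e(q)$.
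\end{lemma}

\begin{proof}
To a point $(u,a)$ of the compact convex set $[0,1]^G\times\prod_e\mathcal A_e$, associate all $(u',a')$ such that $u'_e=U_e(q,z)$ and $a'_e$ attains $\Pi_e(q)$ for every $e$. By continuity, this correspondence has non-empty values and a closed graph. Its values are convex. Indeed, if $\Pi_e(q)=0$ then every point of $\mathcal A_e$ is a maximizer. Otherwise the maximizers are those of the concave function $\sum_\sigma\ln(1-q_\sigma/a_\sigma)$ on the convex subset of $\mathcal A_e$ where all $a_\sigma>q_\sigma$. Kakutani's fixed point theorem~\cite{kakutani} now applies.
\end{proof}

Fix such a choice, and put
\[ G_0=\{e:u_e>\eps^4\},\qquad G_1=\{e:0<u_e\le\eps^4\},\qquad x_e=\frac{m_e+u_e/r}{1+\eps}. \]
Then $0<x_e\le1/r$ on $G_0$, and $0<x_e=m_e\le\eps^3/r$ on $G_1$, while $x_e=0$ for all other edges.

\subsection{The upper bound on \texorpdfstring{$\tau$}{tau}}

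If $b_e>0$ then $U_e(q,z)>\eps^4/2$, and so $\sum_{\sigma\in\partial e}z_\sigma\le\ln(2/\eps^4)\le1/\eps$. In particular every $z_\sigma$ is at most $1/\eps$, and hence $\sum_{e\supset\sigma}b_e\le2\eps^{-2}$. Since $b_e\ge\eps^4/2$ on $G_0$, all co-degrees of $G_0$ are at most $4\eps^{-6}$. Moreover,
\[ \eps^{-2}\sum_\sigma z_\sigma\le\sum_\sigma z_\sigma\sum_{e\supset\sigma}b_e=\sum_eb_e\sum_{\sigma\in\partial e}z_\sigma\le\eps^{-1}\sum_eu_e. \]
Also $\sum_\sigma q_\sigma=R\sum_em_e$. So Theorem~\ref{thm:cover} gives
\begin{align}
\tau(G)&\le(1+5\eps)R\sum_em_e+\left(\frac12+\eps\right)\sum_eu_e+\frac32\nu(G)\notag\\
&\le\left(\frac12+O(\eps)\right)r\sum_ex_e+\frac32\nu(G).\label{eq:tau}
\end{align}

\subsection{The lower bound on \texorpdfstring{$\nu$}{nu}}

For $F\subseteq G_1$, write $m_F(\sigma)=\sum\{m_e:e\in F,\ e\supset\sigma\}$.

\begin{lemma}\label{lem:last}
Let $F\subseteq G_1$ be non-empty. Then $m_F(\sigma)<1$ for every face $\sigma$, and some $e\in F$ satisfies
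\[ \Pi_e(q)\le\prod_{\sigma\in\partial e}(1-m_F(\sigma)). \]
\end{lemma}

\begin{proof}
For $e\in F$ we have $u_e>0$, so $\Pi_e(q)>0$, and so $a_{e\sigma}>q_\sigma$ for all $\sigma\in\partial e$. Fix $\sigma$ with $m_F(\sigma)>0$. Let $\bar a$ be the average of $a_{e\sigma}$ over the edges $e\in F$ containing $\sigma$, weighted by $m_e$. By \eqref{eq:defs},
\[ q_\sigma<\bar a\le\frac{q_\sigma}{m_F(\sigma)}, \]
which shows that $m_F(\sigma)<1$. The function $a\mapsto\ln(1-q_\sigma/a)$ is concave and increasing for $a>q_\sigma$. So Jensen's inequality gives
\[ \sum_{e\in F,\,e\supset\sigma}m_e\ln\left(1-\frac{q_\sigma}{a_{e\sigma}}\right)\le m_F(\sigma)\ln\left(1-\frac{q_\sigma}{\bar a}\right)\le m_F(\sigma)\ln(1-m_F(\sigma)). \]
Summing over $\sigma$, and using that $a_e$ attains $\Pi_e(q)$, we get
\[ \sum_{e\in F}m_e\ln\Pi_e(q)\le\sum_{e\in F}m_e\sum_{\sigma\in\partial e}\ln(1-m_F(\sigma)). \]
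The required inequality therefore holds for at least one $e\in F$.
\end{proof}

Apply the lemma with $F=G_1$, place the resulting edge last, delete it, and repeat. This orders $G_1$, and we put $G_0$ in front in any order. An edge $e\in G_1$ was chosen from the set $F$ consisting of $e$ and its predecessors in $G_1$, so $s_{e\sigma}\le m_F(\sigma)<1$ and
\[ x_e=\frac{u_e}{\eps r}\le\frac{r^{1/8}}{\eps r}\,\Pi_e(q)\le r^{-3/4}\prod_{\sigma\in\partial e}(1-s_{e\sigma}). \]
All hypotheses of Theorem~\ref{thm:matching} now hold for $G_0\cup G_1$, so $\nu(G)\ge(1-2\eps)\sum_ex_e$. Together with \eqref{eq:tau}, this gives $\tau(G)\le(1/2+O(\eps))\,r\,\nu(G)$.\qed

\section{Proof of Theorem~\ref{thm:greedy}}\label{sec:greedy}

We build the complement of a cover by the random greedy algorithm for independent sets; compare Nie and Verstra\"ete~\cite{nv}, who analyze it in regular hypergraphs of large girth. Give the faces independent uniform times in $[0,1]$, and examine them in increasing order of time. A face is \emph{spared} unless some edge containing it has all its other faces spared already. The faces that are not spared form a cover.

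Let $T$ be the random tree in which, starting from a root face, each face independently gives birth to a Poisson number of edges with mean $d$, and each such edge brings $k$ new faces. To any fixed depth, the neighborhood of a given face in $H$ converges in distribution to that of the root of $T$ \cite[Section~3]{bg}. The fate of a face is determined by following paths along which times decrease. The expected number of such paths from the root of $T$ to depth $i$ is at most $(kd)^i/i!$, which tends to $0$. So the process is well defined on $T$, and the probability that a given face of $H$ is spared tends to the corresponding probability for the root.

Let $F(s)$ be the probability that the root has time at most $s$ and is spared. Condition on the root having time $s$. Before that time no edge through the root can stop a face from being spared, so the subtrees at the other faces of these edges evolve as independent copies of the process. The number of edges through the root whose other faces are all spared before time $s$ is therefore Poisson with mean $dF(s)^k$. Thus
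\[ F'(s)=\exp(-dF(s)^k),\qquad F(0)=0, \]
which gives $F(1)=1-g(d)$. Hence $\E\tau(H)\le(g(d)+o(1))N$, and \eqref{eq:conc} completes the proof.\qed

\section{Proofs of Theorems~\ref{thm:random} and~\ref{thm:order}}\label{sec:random}

By passing to subsequences, we may assume that $np\to d\in[0,\infty]$. Basit and Galvin~\cite[Section~1.2]{bg} showed that if $d=0$ then w.h.p.\ $\tau(H)\le(1+o(1))\nu(H)$, which settles this case. For $d>0$ they showed that w.h.p.
\begin{equation}\label{eq:nu}
\nu(H)\ge(\alpha(d)-o(1))\frac Nr,\qquad\text{where }\alpha(d)=1-(kd+1)^{-1/k}\text{ and }\alpha(\infty)=1.
\end{equation}

\subsection{Tur\'an systems}

Let $\theta_k$ be the supremum of $\tau(K_n^{k+1})/\binom nk$ over $n>k$, where $K_n^{k+1}$ is the complete $(k+1)$-graph. Then $\tau(H)\le\theta_kN$. Gao, Kuang, Pikhurko and Wang~\cite[Theorem~1.1]{gkpw} proved that
\begin{equation}\label{eq:gkpw}
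\theta_k\le\frac{4}{k+2}.
\end{equation}
It is standard that $\theta_{k+1}\le\theta_k$: given a cover of $K_n^{k+1}$, order the vertices at random and take the $(k+1)$-sets whose first $k$ vertices form a member of the cover.

For small $k$ we use the next lemma. Its first bound slightly sharpens the estimate in \cite{bg} for Sidorenko's construction~\cite{sidorenko}, which builds on \cite{fr}. The second is due to de Caen, Kreher and Wiseman~\cite{dkw}, and to Giraud for $k=4$.

\begin{lemma}\label{lem:turan}
For integers $k,l\ge2$,
\[ \theta_k\le B(k,l):=\frac1{2l}+\left(1+\frac{k}{2l-2}\right)\left(1-\frac1l\right)^k. \]
If $k$ is even, then also $\theta_k\le1/4+2^{-k}$.
\end{lemma}

\begin{proof}
Order the vertices, color them independently and uniformly with $\mathbb Z_l$, and let $j\in\mathbb Z_l$. For a set $A$, let $w(A)\in\{0,\dots,l-1\}$ be the residue of $j$ plus the sum of its colors. Let $c_0(A)$ be the number of colors missing from $A$, and $c_1(A)$ the number occurring exactly once. Assign an independent uniform bit to every vertex set. If $c_1(\sigma)=0$, take the two largest vertices of each color present in $\sigma$, and call $\sigma$ \emph{even} if the bits of all transversals of these pairs have even sum. Let $\mathcal C$ consist of the faces $\sigma$ such that
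\begin{itemize}
\item $w(\sigma)<c_0(\sigma)$, or
\item $w(\sigma)=c_0(\sigma)$, and either $c_1(\sigma)>0$ or $\sigma$ is even.
\end{itemize}

Let $e$ be a $(k+1)$-set. One of the colors $w(e),w(e)-1,\dots,w(e)-c_0(e)$ occurs in $e$; call it $i$. Deleting any vertex of color $i$ leaves a face $\sigma$ with $w(\sigma)\le c_0(e)\le c_0(\sigma)$. If $i$ occurs once in $e$, or if $c_1(\sigma)>0$, then $\sigma\in\mathcal C$. Otherwise $i$ occurs at least three times. Consider the faces obtained by deleting one of the three largest vertices of color $i$. Each bit in their three sums appears exactly twice, so one of these faces is even. Thus $\mathcal C$ is a cover.

For uniformly random $j$,
\[ \Pr(\sigma\in\mathcal C)\le\frac1l\,\E\left[c_0(\sigma)+\frac{1+c_1(\sigma)}2\right]=B(k,l). \]
For even $k$, take $l=2$ and $j=0$ instead. Then $\mathcal C$ consists of the monochromatic faces and the even faces in which both colors occur a positive even number of times. So $\Pr(\sigma\in\mathcal C)=2^{1-k}+\frac12(\frac12-2^{1-k})=\frac14+2^{-k}$.
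\end{proof}

\subsection{Proof of Theorem~\ref{thm:random}}

Here $k\ge5$. If $d=\infty$, then \eqref{eq:nu} and $\theta_k\le\theta_4\le5/16$ suffice. So let $0<d<\infty$. Put $\omega=k/(k+2)$, except that $\omega=2/3$ when $k=9$. In all cases $r/(1+\omega)\le\ceil{(r+1)/2}$. Let
\[ J(y)=\sum_{j\ge1}\frac{y^j}{j\cdot j!}. \]
The following is verified in Appendix~\ref{app}.

\begin{lemma}\label{lem:num}
For each $k\ge5$ there is $x_0\in(0,1)$ such that $\theta_k\le x_0/(1+x_0)$ and
\[ J\left(\frac{(1-\omega x)^{-k}-(1+x)^{-k}}{k}\right)\le kx\qquad\text{for all }0<x\le x_0. \]
\end{lemma}

Set $q=\alpha(d)/(1+\omega)$ and $x=q/(1-q)$. By \eqref{eq:nu} and Theorem~\ref{thm:greedy}, it is enough to show that $\min\{\theta_k,g(d)\}<q$. If $x>x_0$, then $\theta_k<q$. Suppose that $x\le x_0$. We have $1-q=1/(1+x)$ and $1-\alpha(d)=(1-\omega x)/(1+x)$, so
\[ y:=d(1-q)^k=\frac{(1-\omega x)^{-k}-(1+x)^{-k}}{k}. \]
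By Lemma~\ref{lem:num},
\[ \int_0^{1-q}\exp(d\,v^k)\,\mathrm dv=(1-q)\sum_{j\ge0}\frac{y^j}{j!\,(jk+1)}<(1-q)\left(1+\frac{J(y)}k\right)\le(1-q)(1+x)=1. \]
Hence $g(d)<q$, as required.\qed

\subsection{Proof of Theorem~\ref{thm:order}}

For $0<d\le1$, w.h.p.\ $\tau(H)\le|H|=(d+o(1))N/r$, and $\alpha(d)\ge d\alpha(1)$ by concavity. For $d\ge1$, \eqref{eq:gkpw} gives $\tau(H)\le4N/r$, and $\alpha(d)\ge\alpha(1)$. In both cases \eqref{eq:nu} shows that w.h.p.\ $\tau/\nu\le4/\alpha(1)+o(1)$. The upper bound follows, since
\[ \frac{1}{\alpha(1)}=\frac{1}{1-r^{-1/k}}\le1+\frac{k}{\ln r}. \]

Now let $p=r/n$, and put $M=\binom nr$, so that $\E|H|=pM=(1-o(1))N$ and $pM\le N$. Counting edges through the faces of a minimum cover gives
\[ |H|\le2r\,\tau(H)+\sum_\sigma(d_H(\sigma)-2r)_+. \]
Each $d_H(\sigma)$ has mean and variance at most $r$. As $(v-r)_+\le v^2/(4r)$ for all real $v$, each summand has expectation at most $1/4$. Thus $\E\tau(H)\ge(3/8-o(1))N/r$, and by \eqref{eq:conc}, w.h.p.\ $\tau(H)\ge N/(3r)$.

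Matchings are independent sets in the adjacency graph on all $M$ of the $r$-sets. By convexity, for large $n$ a family $W$ of at least $r^{-4}M$ of these sets contains at least
\[ N\binom{r|W|/N}{2}\ge\frac{4r^2}{5N}\binom{|W|}{2} \]
adjacent pairs. Apply Lemma~\ref{lem:kw} with $M'=r^{-4}M$ and $j=\ceil{5N\ln r/r^2}$. The expected number of matchings of size $2j$ in $H$ is at most
\[ p^{2j}\binom Mj\binom{M'}j\le\left(\frac{\ee N}{jr^2}\right)^{2j}\le\left(\frac{\ee}{5\ln r}\right)^{2j}=o(1). \]
So w.h.p.\ $\nu(H)\le11N\ln r/r^2$, and the lower bound follows.\qed

\appendix

\section{Proof of Lemma~\ref{lem:num}}\label{app}

Write $y$ for the argument of $J$ in the lemma, and let $Y(x)=(1-\omega x)^{-k}/k\ge y$.

Suppose first that $x\le1/k$. Since $\omega\le k/(k+2)$, we have $(1-\omega x)^{-1}\le1+x$. So $ky\le\ee^{kx}-\ee^{-kx}\le2.4\,kx$. As $k\ge5$, this gives $y\le kx/2\le1/2$, and then $J(y)\le\ee^y-1\le2y\le kx$.

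Similarly $Y(1/k)\le\ee/5$, so $J(Y(1/k))<1$. The function $J(Y(x))-kx$ is convex. It therefore remains to find $x_0\in[1/k,1)$ with
\begin{equation}\label{eq:check}
\theta_k\le\frac{x_0}{1+x_0}\qquad\text{and}\qquad J(Y(x_0))\le kx_0.
\end{equation}

For $k\ge42$, take $x_0=4.2/k$. The first inequality follows from \eqref{eq:gkpw}. For the second,
\[ Y(x_0)\le\frac1k\exp\left(\frac{4.2k}{k-2.2}\right)<2.02,\qquad J(2.02)<3.75<4.2. \]

For $5\le k\le41$ we use the table below. Its second column comes from Lemma~\ref{lem:turan} and the monotonicity of $\theta_k$.

In a row with several values of $k$, it suffices to check the second inequality of \eqref{eq:check} at the largest one. Indeed, in those rows $k\ge12$ and $kx_0\ge2.9$, so the derivative of $\ln(Y(x_0)/k)$ with respect to $k$ is at least $kx_0/(k+2)-2/k>0$. Since $J(v)/v$ is increasing, $J(Y(x_0))/k$ increases with $k$.

The last three columns are evaluated at the largest $k$ of the row. In evaluating $J$, the terms after the tenth contribute less than $10^{-4}$.

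\begin{center}
\begin{tabular}{|c|c|c|c|c|c|}
\hline
$k$ & $\theta_k\le$ & $x_0$ & $Y(x_0)\le$ & $J(Y(x_0))\le$ & $kx_0$\\
\hline
5 & $5/16$ & 0.455 & 1.43 & 2.17 & 2.275\\
6 & $17/64$ & 0.362 & 1.12 & 1.54 & 2.172\\
7 & $17/64$ & 0.362 & 1.45 & 2.21 & 2.534\\
8 & $65/256$ & 0.341 & 1.60 & 2.56 & 2.728\\
9 & $65/256$ & 0.341 & 1.14 & 1.57 & 3.069\\
10 & $B(10,3)$ & 0.295 & 1.69 & 2.79 & 2.950\\
11 & $B(11,3)$ & 0.266 & 1.51 & 2.35 & 2.926\\
12--13 & $B(12,3)$ & 0.247 & 1.77 & 3.01 & 3.211\\
14--15 & $B(14,3)$ & 0.223 & 1.79 & 3.06 & 3.345\\
16--18 & $B(16,4)$ & 0.193 & 1.73 & 2.90 & 3.474\\
19--23 & $B(19,4)$ & 0.167 & 2.02 & 3.75 & 3.841\\
24--30 & $B(24,5)$ & 0.135 & 1.94 & 3.50 & 4.050\\
31--41 & $B(31,6)$ & 0.109 & 2.20 & 4.37 & 4.469\\
\hline
\end{tabular}
\end{center}

In every row the second entry is at most $x_0/(1+x_0)$, and the fifth is less than the sixth. This proves \eqref{eq:check}, and with it Lemma~\ref{lem:num}.\qed

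\end{document}
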